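\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tabularx}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\term}[1]{\textbf{#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Gr}{\mathrm{Gr}_{\geq 0}}
\newcommand{\LG}{\mathrm{LG}^R_{\geq 0}}
\newcommand{\OG}{\mathrm{OG}_{\geq 0}}
\newcommand{\cell}[1]{\Pi^{>0}_{#1}}
\newcommand{\lcell}[1]{\Pi^{>0,R}_{#1}}
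\newcommand{\gcell}[1]{\Pi^{>0,\Gamma}_{#1}}
\newcommand{\xx}{\mathsf{x}}
\newcommand{\yy}{\mathsf{y}}
\newcommand{\oc}[1]{\lVert #1\rVert}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\refl}{ref}
\DeclareMathOperator{\swap}{swap}
\DeclareMathOperator{\cone}{Cone}

\title[Symmetric bridges and regularity]{Symmetric bridges and the regularity of the Lagrangian Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Shevchenko's totally nonnegative Lagrangian Grassmannian $\LG(n,2n)$ is a regular CW complex: the closure of every cell is a closed ball. The same holds for the part of the totally nonnegative Grassmannian fixed by any group of rotations, reflections and dualities, and for Lam's compactified space of electrical networks. In particular, we prove the regularity conjecture of Galashin and Pylyavskyy for the planar Ising model. The main tool is a criterion that deduces regularity from the flows given by adding bridges.
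\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \term{totally nonnegative Grassmannian} $\Gr(k,m)$ of Lusztig and Postnikov \cite{Lus,Pos} is a union of positroid cells. Postnikov conjectured that they form a \term{regular CW complex}, meaning that the closure of each cell is a closed ball with that cell as its interior. Such a complex is determined up to homeomorphism by its face poset. The conjecture was proved by Galashin, Karp and Lam \cite{GKL2}, following Hersh's work on totally nonnegative unipotent matrices \cite{Her}. Their theorem has since been extended to Kac--Moody flag varieties \cite{BH} and to wonderful compactifications \cite{HX}.

Several spaces of interest are linear slices of $\Gr(k,m)$, and most of them are defined by a symmetry. One is the Lagrangian Grassmannian $\LG(n,2n)$ of Shevchenko \cite{She}, which corresponds to plabic graphs invariant under a half-turn combined with a color swap. Shevchenko showed that its strata are open cells, found their closure relations, and proved that the whole space is a ball. Tessler \cite[Theorems 4.1 and 4.3]{Tes} recently obtained the ball property and the cell decomposition for an arbitrary symmetry group. The table summarizes the results known to us.

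\begin{center}
\small
\begin{tabularx}{\textwidth}{|X|l|X|}
\hline
\textbf{Space} & \textbf{Symmetry} & \textbf{Known topology}\\ \hline
$\Gr(k,m)$ & none & regular \cite{GKL2}\\ \hline
Karpman's Lagrangian Grassmannian & reflection with swap & regular \cite{Kar,GKL2}\\ \hline
$\LG(n,2n)$ & half-turn with swap & cells, ball \cite{She}\\ \hline
$\OG(n,2n)$ (Ising model) & swap & cells, ball \cite{GP}\\ \hline
Cyclic symmetry loci & rotation & cells, ball \cite{Fra}\\ \hline
Symmetric Grassmannians & any group of these & cells, ball \cite{Tes}\\ \hline
Electrical networks & (a linear slice) & cells \cite{Lam2}, ball \cite{GKL1}\\ \hline
\end{tabularx}
\end{center}

In the last five rows, the ball theorem concerns only the closure of the top cell.

\begin{question}\label{q}
Is the closure of every cell a ball? Are these spaces regular CW complexes?
\end{question}

For $\OG(n,2n)$ this is \cite[Conjecture 9.1]{GP}, and the same expectation for electrical networks is recorded in \cite[Section 9]{GP}. We answer Question~\ref{q} affirmatively for every row of the table.

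\subsection{Main results}
The space $\LG(n,2n)$ consists of the points of $\Gr(n,2n)$ that are isotropic for
\[
R(u,v)=\sum_{i=1}^n(-1)^{i-1}(u_iv_{n+i}-u_{n+i}v_i).
\]
Let $\B^R(n,2n)$ be the set of bounded affine permutations $f$ for which $i\mapsto f(i)-n$ is an involution, with the circular Bruhat order. By \cite[Theorem 1.2]{She}, these index the nonempty intersections $\lcell f$ of $\LG(n,2n)$ with positroid cells. The dimension of $\lcell f$ is $\binom{n+1}2-\ell_R(f)$, where $\ell_R$ is the symmetric length defined there. We write $\oc Q$ for the order complex of a poset $Q$, and $\cone(Y)$ for the open cone over a space $Y$.

\begin{theorem}\label{thm:LG}
\begin{enumerate}
\item For every $g\in\B^R(n,2n)$, the closure of $\lcell g$ is homeomorphic to a closed ball of dimension $\binom{n+1}2-\ell_R(g)$, with interior $\lcell g$. Thus $\LG(n,2n)$ is a regular CW complex.
\item There is a homeomorphism $\LG(n,2n)\to\oc{\B^R(n,2n)}$ taking the closure of each $\lcell g$ onto $\oc{\{f\mid f\le g\}}$.
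\item Each cell $\lcell f$ has an open neighborhood homeomorphic to $\lcell f\times\cone\oc{\{g\mid g>f\}}$, compatibly with the cells.
\end{enumerate}
\end{theorem}

The case of maximal $g$ in (1) is the ball theorem of \cite{She}. Theorem~\ref{thm:LG} also realizes an order ideal of the Bruhat order on affine involutions, turned upside down, as the face poset of a regular CW ball.

\begin{example}\label{ex:tetra}
The space $\LG(2,4)$ is given by $\Delta_{13}=\Delta_{24}$. The Pl\"ucker relation becomes $\Delta_{13}^2=\Delta_{12}\Delta_{34}+\Delta_{14}\Delta_{23}$. Hence $(\Delta_{12}:\Delta_{23}:\Delta_{34}:\Delta_{14})$ identifies $\LG(2,4)$ with a tetrahedron, and its $15$ cells with the open faces.
\end{example}

We deduce Theorem~\ref{thm:LG} from a statement about all symmetries. Let $G(k,m)$ be the group of permutations of the Pl\"ucker coordinates generated by rotation, reflection and, if $m=2k$, complementation of the index sets. It acts on $\Gr(k,m)$ and on the poset $\B(k,m)$ of positroid cells; see Section~\ref{sec:sym}.

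\begin{theorem}\label{thm:sym}
For every subgroup $\Gamma\subset G(k,m)$, the positroid stratification makes the fixed locus $\Gr(k,m)^\Gamma$ a regular CW complex, homeomorphic to a closed ball, with face poset $\B(k,m)^\Gamma$.
\end{theorem}

\begin{theorem}\label{thm:elec}
Lam's compactified space $E_n$ of circular planar electrical networks is a regular CW complex.
\end{theorem}

\begin{corollary}\label{cor:ising}
The space $\OG(n,2n)$ is a regular CW complex, and there is a cell-preserving homeomorphism $\OG(n,2n)\cong E_n$.
\end{corollary}

Galashin and Pylyavskyy \cite[Section 9]{GP} ask for a \emph{natural} cell-preserving homeomorphism between these two spaces. Corollary~\ref{cor:ising} gives existence only.

\subsection{Regularity from bridges}
The proofs in \cite{GKL2,BH,HX} construct a local product structure along every cell, show that closed cells are manifolds with boundary, and finish with the Poincar\'e conjecture. We keep their last step but construct no product charts. Adding a symmetric collection of bridges defines a flow, and we use these flows to prove a much weaker statement: \emph{each open cell is locally contractible at every point of its closure} (Proposition~\ref{prop:LC}). Together with a triangulation and an argument on the face poset, this turns out to be enough (Theorem~\ref{thm:criterion}). We do not use the regularity theorem of \cite{GKL2}; for trivial $\Gamma$ we obtain another proof of its Grassmannian case.

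Some of the ingredients have earlier versions. That a contractibility statement could give regularity in total positivity was proposed by Davis, Hersh and Miller \cite{DHM}, for fibers of parametrizations. Our exit time is the bridge removal of \cite[Section 7]{Lam1} and \cite[Lemma 5.9]{She}. Proposition~\ref{prop:intervals} is an instance of the known sphericity of intervals in posets with special matchings \cite{Hul,AHH}; we include a short proof.

\section{Background}\label{sec:background}

\subsection{Positroid cells}
Fix $0<k<m$, and let $V$ be the real vector space with coordinates $\Delta_I$, $I\in\binom{[m]}k$. We regard $\Gr(k,m)$ as a compact semialgebraic subset of the affine chart $\sum_I\Delta_I=1$ of $\PP(V)$. The following facts are from \cite{Pos,KLS,Lam1}.

Let $\B(k,m)$ be the set of bijections $f\colon\ZZ\to\ZZ$ with $f(i+m)=f(i)+m$, $i\le f(i)\le i+m$ and $\sum_{i=1}^m(f(i)-i)=km$. A point with periodically extended columns $v_i$ determines the element
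\[
f(i)=\min\{j\geq i\mid v_i\in\operatorname{span}(v_{i+1},\dots,v_j)\}
\]
of $\B(k,m)$. The points of $\Gr(k,m)$ with a given $f$ form the \term{positroid cell} $\cell f$. Equivalently, $\cell f$ consists of the points whose set of nonzero Pl\"ucker coordinates is a certain collection $\M_f$, the \term{positroid} of $f$.

We write $f\le g$ if $\M_f\subset\M_g$. This is the circular Bruhat order, dual to the affine Bruhat order. Its greatest element is $i\mapsto i+k$, the only increasing element of $\B(k,m)$. Clearly $\overline{\cell g}\subset\bigcup_{f\le g}\cell f$.

\subsection{Adding bridges}
For $i\in\ZZ/m\ZZ$, define linear operators on $V$ by
\[
(\xx_i\Delta)_I=\begin{cases}\Delta_{I\setminus\{i+1\}\cup\{i\}},& i\notin I,\ i+1\in I,\\0,&\text{otherwise,}\end{cases}
\qquad \yy_i=\xx_i^{T}.
\]
Thus $\xx_i$ moves an element of an index set from $i$ to $i+1$, and $\yy_i$ moves it back. Both have square zero. We call them \term{bridge operators}, since $\exp(t\xx_i)$ and $\exp(t\yy_i)$ add a bridge of weight $t$ to a plabic network. Let $s_i$ be the simple transposition of period $m$ exchanging $i$ and $i+1$.

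\begin{lemma}[{\cite[Section 7]{Lam1}; see also \cite[Section 2.5]{She}}]\label{lem:bridge}
Let $X\in\cell f$ and $t>0$.
\begin{enumerate}
\item The point $\exp(t\xx_i)X$ lies in $\cell{fs_i}$ if $f(i)>f(i+1)$, and in $\cell f$ otherwise.
\item The point $\exp(t\yy_i)X$ lies in $\cell{s_if}$ if $f^{-1}(i)>f^{-1}(i+1)$, and in $\cell f$ otherwise.
\end{enumerate}
\end{lemma}

When the cell changes, we say that the operator \term{enlarges} $f$. This happens exactly when $\M_f$ is not closed under the corresponding move.

\subsection{Grassmann necklaces}
Order $[m]$ cyclically starting from $i$, and compare $k$-subsets termwise. Then $\M_f$ has a least element $I_i^{\min}(f)$ and a greatest element $I_i^{\max}(f)$. The \term{Grassmann necklace} $(I_i^{\min}(f))_{i\in[m]}$ determines $f$.

\begin{theorem}[{\cite[Theorem 12.7]{Pos}, \cite[Sections 5 and 7]{MS}}]\label{thm:param}
Each $\cell f$ is a smooth submanifold of $\PP(V)$. It has a diffeomorphic parametrization by some $\RR_{>0}^d$ in which every $\Delta_I$, $I\in\M_f$, is a Laurent polynomial with positive coefficients. For $I=I_i^{\min}(f)$ and $I=I_i^{\max}(f)$, this polynomial is a monomial.
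\end{theorem}

The parametrization is the boundary measurement map of a reduced plabic graph. The last sentence says that each of these sets is the boundary of exactly one matching.

\subsection{Topological tools}
Manifolds are topological unless called smooth, smooth submanifolds are embedded, and $S^{-1}=\varnothing$. A compact manifold has a collared boundary \cite{Br2}, so it is homotopy equivalent to its interior. We use the Poincar\'e conjecture \cite{New,Fre,MT} in two forms. The second follows from the first and \cite{Br1,Br2}; see \cite[Section 3]{GKL2}.

\begin{theorem}\label{thm:poincare}
\begin{enumerate}
\item A closed $e$-manifold homotopy equivalent to $S^e$ is homeomorphic to $S^e$.
\item A compact contractible $e$-manifold with boundary homeomorphic to $S^{e-1}$ is homeomorphic to a closed ball.
\end{enumerate}
\end{theorem}

Order-preserving maps $\varphi,\psi\colon Q\to Q'$ with $\varphi\le\psi$ induce homotopic maps $\oc Q\to\oc{Q'}$ \cite[Section 10]{Bj}. We abbreviate the order complex of an open interval $(f,g)$ to $\oc{f,g}$. Two more elementary facts will be needed.

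\begin{lemma}\label{lem:interleave}
Let $A_1\supset A_2\supset\cdots$ and $B_1\supset B_2\supset\cdots$ be subspaces of a space. Suppose each $A_i$ contains some $B_j$ and each $B_j$ contains some $A_i$. If all inclusions within each sequence are homotopy equivalences, then $A_1\simeq B_1$.
\end{lemma}

\begin{proof}
Choose $B_{j'}\subset A_{i'}\subset B_j\subset A_i$. The middle inclusion has both a left and a right homotopy inverse.
\end{proof}

\begin{lemma}\label{lem:coning}
Let a compact metrizable space $Y$ be partitioned into a closed set $A$, possibly empty, and sets $Y_h$ indexed by a finite poset $Q$. Suppose that each $D_h=A\cup\bigcup_{h'\le h}Y_{h'}$ is a closed ball with interior $Y_h$. Then there is a homeomorphism from $Y$ to the join $A*\oc Q$ taking each $D_h$ onto $A*\oc{Q_{\le h}}$.
\end{lemma}

\begin{proof}
Start with the identity on $A$ and follow a linear extension of $Q$. On reaching $h$, we have already identified $\partial D_h$ with $A*\oc{Q_{<h}}$. Both $D_h$ and $A*\oc{Q_{\le h}}$ are closed cones over these subspaces, so we extend radially.
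\end{proof}

\section{Symmetric Grassmannians}\label{sec:sym}

Consider the following permutations of $\binom{[m]}k$, the last one only when $m=2k$:
\[
\rot(I)=I+1\pmod m,\qquad \refl(I)=m+1-I,\qquad \swap(I)=[m]\setminus I.
\]
They generate a finite group $G(k,m)$, which acts on $V$ by permuting coordinates. This action preserves $\Gr(k,m)$. Indeed, the generators come from the signed cyclic shift, the reversal of columns, and the orthogonal complement with alternating signs; see \cite[Section 2.1]{Tes}. So $G(k,m)$ permutes the positroids and acts on the poset $\B(k,m)$.

Fix a subgroup $\Gamma$. Since it preserves $\sum_I\Delta_I$, its fixed locus is the linear slice
\[
\Gr(k,m)^\Gamma=\{X\in\Gr(k,m)\mid\Delta_{\gamma I}(X)=\Delta_I(X)\text{ for all }\gamma\in\Gamma\text{ and all }I\}.
\]
Put $\gcell f=\cell f\cap\Gr(k,m)^\Gamma$. This set is empty unless $f\in\B(k,m)^\Gamma$.

\subsection{The open cells}
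Cell decompositions of these loci were constructed in \cite[Theorem 4.3]{Tes}, and in \cite{She} for $\LG(n,2n)$. We need the cells to be smooth, so we give an independent proof. It uses the fact, familiar from mirror symmetry \cite{Gal}, that a proper positive Laurent polynomial has a single positive critical point.

\begin{proposition}\label{prop:cells}
For $f\in\B(k,m)^\Gamma$, the set $\gcell f$ is a nonempty smooth submanifold of $\PP(V)$, homeomorphic to a Euclidean space.
\end{proposition}

\begin{proof}
Define a smooth function on $\cell f$ by
\[
\Phi=\Big(\sum_I\Delta_I\Big)\prod_{i=1}^m\big(\Delta_{I_i^{\min}(f)}\,\Delta_{I_i^{\max}(f)}\big)^{-1/(2m)}.
\]
Rotation takes the sets $I^{\min}_i$ of a positroid to those of its image, and likewise the sets $I^{\max}_i$. Reflection and complementation exchange the two families. Hence $\Phi$ is $\Gamma$-invariant.

The sublevel sets of $\Phi$ are compact. To see this, normalize $\sum_I\Delta_I=1$. If $\Phi\le C$, then $\Delta_{I_i^{\min}(f)}\geq C^{-2m}$ for all $i$. A limit of such points has a positroid that is contained in $\M_f$ and contains every $I_i^{\min}(f)$. It therefore has the same necklace as $f$, and lies in $\cell f$.

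Take logarithms of the coordinates in Theorem~\ref{thm:param}. Then $\Phi=\sum_j a_je^{\lambda_j}$, with $a_j>0$ and linear forms $\lambda_j$ on $\RR^d$. The $\lambda_j$ span the dual space, since otherwise $\Phi$ would be constant on a line. So the Hessian $\sum_ja_je^{\lambda_j}\lambda_j^2$ is positive definite everywhere. It follows that $\Phi$ has exactly one critical point $X_0$, a nondegenerate minimum. By uniqueness, $X_0\in\gcell f$.

Choose a $\Gamma$-invariant Riemannian metric on $\cell f$. Each component of the fixed set $\gcell f$ is a closed smooth submanifold, and the invariant vector field $\nabla\Phi$ is tangent to it. Thus $X_0$ is the only critical point of the restriction of $\Phi$ to $\gcell f$. Every component contains a minimum of this restriction, so $\gcell f$ is connected. By the Morse lemma, a small sublevel set in $\gcell f$ is a ball. The normalized gradient flow identifies the rest with the product of its boundary and a ray.
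\end{proof}

\subsection{Adding symmetric bridges}
For a set $O$ of bridge operators, put
\[
\beta^O_t=\exp\Big(t\sum_{\mathsf s\in O}\mathsf s\Big).
\]
This is a smooth flow on $\PP(V)$. We do not assume that the operators in $O$ commute. Call $f$ \term{$O$-pure} if either all operators in $O$ enlarge $f$, or none does.

\begin{lemma}\label{lem:O}
There is an order-preserving map $f\mapsto f^O$ from $\B(k,m)$ to itself such that:
\begin{enumerate}
\item $\beta^O_t(\cell f)\subset\cell{f^O}$ for all $t>0$;
\item $f^O\neq f$ if and only if some operator in $O$ enlarges $f$;
\item each fiber of the map contains at most two $O$-pure elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\M$ be the closure of $\M_f$ under the moves in $O$. It can be reached by adding bridges from $O$ one at a time until the positroid stops growing. By Lemma~\ref{lem:bridge}, $\M=\M_{f^O}$ for some $f^O$ in the double coset $W'fW$, where
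\[
W=\langle s_i\mid\xx_i\in O\rangle,\qquad W'=\langle s_i\mid\yy_i\in O\rangle .
\]
The map $f\mapsto f^O$ clearly preserves order and satisfies (2).

By the Lie product formula, $\beta^O_t$ is a limit of products of operators $\exp(a\mathsf s)$ with $a>0$ and $\mathsf s\in O$. So it preserves the closed set $\Gr(k,m)$. The bridge operators have nonnegative entries, so the exponential series shows that $\beta^O_t$ takes a nonnegative vector with support $\M_f$ to one with support $\M$. This proves (1).

For (3), let $f$ be $O$-pure with $f^O=h\neq f$. We show that $h$ determines $f$. The orbits of $W$ and $W'$ on $\ZZ$ are intervals. All operators in $O$ enlarge $f$, so $f$ decreases on each $W$-orbit $A$, and $f^{-1}$ decreases on each $W'$-orbit $B$. By periodicity, these orbits are finite. The numbers $|f(A)\cap B|$ depend only on the double coset of $f$, and hence only on $h$. By monotonicity, they determine all the sets $A\cap f^{-1}(B)$ and $f(A)\cap B$. Finally, $f$ is the decreasing bijection from the first of these sets to the second.
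\end{proof}

\begin{lemma}\label{lem:orbit}
The group $\Gamma$ permutes the bridge operators by conjugation. If $O$ is an orbit, then $\beta^O_t$ preserves $\Gr(k,m)^\Gamma$ for $t\geq0$, and every $f\in\B(k,m)^\Gamma$ is $O$-pure.
\end{lemma}

\begin{proof}
Conjugation by $\rot$, $\refl$ and $\swap$ sends $\xx_i$ to $\xx_{i+1}$, $\yy_{m-i}$ and $\yy_i$, respectively, and it commutes with transposition. This gives the first claim, and shows that $\beta_t^O$ commutes with $\Gamma$. A $\Gamma$-invariant positroid closed under one move in $O$ is closed under all of them.
\end{proof}

\begin{example}
In Example~\ref{ex:tetra}, take the orbit $O=\{\xx_1,\yy_3\}$. The flow fixes $\Delta_{12}$, $\Delta_{34}$ and $\Delta_{14}$, and acts by
\[
\Delta_{13}\mapsto\Delta_{13}+t\Delta_{14},\qquad\Delta_{23}\mapsto\Delta_{23}+2t\Delta_{13}+t^2\Delta_{14}.
\]
Five open faces of the tetrahedron satisfy $\Delta_{23}=0<\Delta_{13}+\Delta_{14}$. Each sweeps out the face obtained by adding the vertex $23$. The other five faces are fixed pointwise.
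\end{example}

\section{Bridge flows}\label{sec:flows}

We now isolate the properties found in Section~\ref{sec:sym}.

\begin{definition}\label{def:flow}
A \term{stratified space} is a compact semialgebraic subset $Z$ of an affine chart of a real projective space $\PP$, partitioned into nonempty semialgebraic sets $Z_f$. The indices form a finite poset $P$ with a greatest element $\hat1$, and we require
\begin{equation}\label{eq:closure}
\overline{Z_g}\subset\bigcup_{f\le g}Z_f\quad\text{for all }g\in P.
\end{equation}
A \term{bridge flow} on $Z$ is a smooth flow $(\beta_t)_{t\in\RR}$ on $\PP$, together with an order-preserving map $g\mapsto g^+$ from $P$ to itself that is at most two-to-one, such that
\[
\beta_t(Z_g)\subset Z_{g^+}\quad\text{for all }t>0.
\]
We call $g$ and $Z_g$ \term{low} for this flow if $g^+\neq g$, and \term{high} otherwise.
\end{definition}

The goal of this section and the next is the following criterion.

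\begin{theorem}\label{thm:criterion}
Let $Z$ be a stratified space such that:
\begin{enumerate}
\item[(A)] each $Z_f$ is a smooth submanifold of $\PP$, homeomorphic to $\RR^{d(f)}$;
\item[(B)] each $f\neq\hat1$ is low for some bridge flow on $Z$.
\end{enumerate}
Then $Z$ is a regular CW complex with face poset $P$. In particular, $Z$ is a closed ball.
\end{theorem}

\subsection{Removing bridges}
In this subsection we fix a bridge flow and assume neither (A) nor (B). From $\beta_{2t}=\beta_t\beta_t$ we get $g^{++}=g^+$. Letting $t\to0$ in \eqref{eq:closure} gives $g\le g^+$. So each nonempty fiber of $g\mapsto g^+$ consists of one high element and at most one low element. When the fiber containing $g$ has a low element, we denote it by $g^-$.

For $p\in Z$, the set of $t\geq0$ with $\beta_{-t}(p)\in Z$ is a closed interval starting at $0$. Let $c(p)\in[0,\infty]$ be its length, the \term{exit time} of $p$. If $c(p)$ is finite, put $\pi(p)=\beta_{-c(p)}(p)$.

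\begin{lemma}\label{lem:exit}
\begin{enumerate}
\item Let $p$ lie in a low stratum. Then $c(p)=0$. Moreover, $c(q)\to0$ and $\pi(q)\to p$ as $q\to p$ in $Z$.
\item Let $h$ be high, and suppose that $Z_h$ is a smooth submanifold. The set $Z_h'=\{p\in Z_h\mid c(p)<\infty\}$ is open in $Z_h$, and it is nonempty exactly when $h^-$ exists. In that case
\[
Z_{h^-}\times(0,\infty)\to Z_h',\qquad(q,t)\mapsto\beta_t(q)
\]
is a homeomorphism with inverse $(\pi,c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t>0$, the set $\{c\geq t\}=\beta_t(Z)$ is closed and meets only high strata. Hence $c$ is upper semicontinuous and vanishes on low strata. This gives (1).

For (2), note that $\beta_t(Z_h)\subset Z_h$ for $t\geq0$. So the vector field generating $\beta$ is tangent to $Z_h$. It generates a local flow on $Z_h$, which agrees with $\beta$. In particular, $c>0$ on $Z_h$.

Let $p\in Z_h$ and $0<t<c(p)$. The point $\beta_{-t}(p)$ has positive exit time, so it lies in a high stratum. That stratum flows into $Z_h$, so it equals $Z_h$. Thus the local flow on $Z_h$ is defined at $(p,-t)$. Its domain is open, so $c(q)\geq t$ for all $q\in Z_h$ near $p$. Therefore $c$ is also lower semicontinuous on $Z_h$, and hence continuous there.

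If $p\in Z_h'$, then $\pi(p)$ lies in a stratum $Z_g$ with $g^+=h$. Since $c(\pi(p))=0$, we have $g\neq h$, so $g=h^-$. Conversely, if $q\in Z_{h^-}$, then $c(\beta_t(q))=t$ by (1). So the two continuous maps are mutually inverse.
\end{proof}

\begin{remark}
The exit time need not be continuous on $Z$, even where it is finite. Take the flow of $\xx_1$ on $\Gr(2,4)$. A generic point with zero third column has $c=\Delta_{24}/\Delta_{14}>0$. It is a limit of points with $\Delta_{23}=0<\Delta_{13}$, where $c=0$. This is why bridge parametrizations do not directly describe closed cells.
\end{remark}

\subsection{Local contractibility}
From now until the end of the proof of Theorem~\ref{thm:criterion}, we assume (A) and (B).

\begin{definition}
A subset $Y\subset Z$ is \term{locally contractible at} $p\in Z$ if $p\in\overline Y$, and every neighborhood $U$ of $p$ in $Z$ contains a neighborhood $U'$ of $p$ such that the inclusion $U'\cap Y\to U\cap Y$ is null-homotopic.
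\end{definition}

\begin{proposition}\label{prop:LC}
If $f\le g$ and $p\in Z_f$, then $Z_g$ is locally contractible at $p$. In particular, equality holds in \eqref{eq:closure}.
\end{proposition}

\begin{proof}
We use downward induction on $f$. If $f=\hat1$, then $g=f$, and the claim holds because $Z_f$ is a manifold. Otherwise, choose a bridge flow for which $f$ is low, and put $h=g^+$. Then $f<f^+\le h$.

\emph{Step 1: $Z_h$ is locally contractible at $p$.} For $t>0$ we have $\beta_t(p)\in Z_{f^+}$. By induction, $Z_h$ is locally contractible at each of these points. Letting $t\to0$ gives $p\in\overline{Z_h}$.

Let $U$ be an open neighborhood of $p$, and choose $t>0$ with $\beta_{[0,t]}(p)\subset U$. There is a neighborhood $U_1\subset U$ of $\beta_t(p)$ such that $U_1\cap Z_h\to U\cap Z_h$ is null-homotopic. Choose a neighborhood $U'$ of $p$ with
\[
\beta_{[0,t]}(U')\subset U,\qquad\beta_t(U')\subset U_1 .
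\]
Since $h$ is high, the forward flow preserves $Z_h$. It therefore gives a homotopy from the inclusion $U'\cap Z_h\to U\cap Z_h$ to a map that factors through $U_1\cap Z_h$. So this inclusion is null-homotopic.

\emph{Step 2: $Z_g$ is locally contractible at $p$.} If $g=h$, we are done. Otherwise $g=h^-$. By Lemma~\ref{lem:exit}, $\pi$ is defined and continuous on the part of $Z_h$ near $p$, takes values in $Z_g$, and tends to $p$ at $p$. Hence $p\in\overline{Z_g}$.

Given $U$, choose an open neighborhood $U_1$ of $p$ on which $c$ is finite, with $\pi(U_1)\subset U$. By Step 1, there is an open neighborhood $U_2\subset U_1$ of $p$ such that $U_2\cap Z_h\to U_1\cap Z_h$ is null-homotopic. Choose $t>0$ and a neighborhood $U'\subset U$ of $p$ with $\beta_t(U')\subset U_2$. The composition
\[
U'\cap Z_g\xrightarrow{\ \beta_t\ }U_2\cap Z_h\hookrightarrow U_1\cap Z_h\xrightarrow{\ \pi\ }U\cap Z_g
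\]
is the inclusion, and it is null-homotopic.
\end{proof}

\subsection{Intervals in the face poset}
We first obtain a lifting property.

\begin{lemma}\label{lem:lift}
Fix a bridge flow and a low element $f$. Then $d(f^+)=d(f)+1$, and $[f,f^+]=\{f,f^+\}$. For every $g\geq f$, the element $g^-$ exists and $f\le g^-\le g$. The map $g\mapsto g^-$ preserves order on $P_{\geq f}$.
\end{lemma}

\begin{proof}
The dimension formula follows from Lemma~\ref{lem:exit}(2). If $f\le g\le f^+$, then $g^+=f^+$, so $g\in\{f,f^+\}$.

Let $g\geq f$. If $g$ is low, then $g^-=g$. Suppose $g$ is high. By Proposition~\ref{prop:LC}, a point $p\in Z_f$ is a limit of points $q\in Z_g$. By Lemma~\ref{lem:exit}, $g^-$ exists, and $p$ is a limit of the points $\pi(q)\in Z_{g^-}$. Hence $f\le g^-\le g$.

Finally, if $f\le g\le h$, apply this to the low element $g^-\le h$ to get $g^-\le h^-$.
\end{proof}

\begin{proposition}\label{prop:intervals}
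If $f<g$, then $d(f)<d(g)$, and $\oc{f,g}$ is homeomorphic to $S^{d(g)-d(f)-2}$.
\end{proposition}

\begin{proof}
We first prove the statement with a homotopy equivalence in place of the homeomorphism, by downward induction on $f$. Choose a bridge flow for which $f$ is low. We use Lemma~\ref{lem:lift} throughout.

\emph{Case 1: $g$ is low.} Then $f^+<g^+$ and $d(g^+)-d(f^+)=d(g)-d(f)$. So it suffices to show that $\oc{f,g}\simeq\oc{f^+,g^+}$. Put
\[
A=(f,g)\setminus\{f^+\},\qquad B=(f^+,g^+)\setminus\{g\}.
\]
Neither set meets $\{f,f^+,g,g^+\}$. Hence $h\mapsto h^+$ maps $A$ to $B$, and $h\mapsto h^-$ maps $B$ to $A$. These maps are homotopy inverse, because $(h^+)^-\le h$ and $(h^-)^+\geq h$. If $f^+\not\le g$, then $A$ and $B$ are the whole intervals, and we are done.

If $f^+<g$, let $C=(f^+,g)$, which is contained in both $A$ and $B$. The element $f^+$ is minimal in $(f,g)$, and $g$ is maximal in $(f^+,g^+)$. So $\oc{f,g}$ and $\oc{f^+,g^+}$ arise from $\oc A$ and $\oc B$, respectively, by attaching a cone along $\oc C$. The equivalence $h\mapsto h^+$ restricts on $C$ to a map homotopic to the inclusion, since $h\le h^+$. Hence the two spaces are homotopy equivalent.

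\emph{Case 2: $g$ is high.} If $g=f^+$, then $(f,g)$ is empty and $d(g)=d(f)+1$, as required. Otherwise $f<g^-$, and $g^-$ is maximal in $(f,g)$. The poset $A=(f,g)\setminus\{g^-\}$ contains $f^+$ and is preserved by $h\mapsto h^+$. It is contractible, since $h\le h^+\geq f^+$. Now $\oc{f,g}$ is $\oc A$ with a cone attached along $\oc{f,g^-}$. So it is homotopy equivalent to the suspension of $\oc{f,g^-}$. Since $d(g)=d(g^-)+1$, Case 1 applied to $g^-$ finishes the induction.

To get a homeomorphism, we induct on $d(g)-d(f)$. The link of a vertex $h$ in $\oc{f,g}$ is $\oc{f,h}*\oc{h,g}$, a sphere of dimension $d(g)-d(f)-3$. So $\oc{f,g}$ is a closed manifold of dimension $d(g)-d(f)-2$, and Theorem~\ref{thm:poincare}(1) applies.
\end{proof}

\section{Cell structure}\label{sec:structure}

\subsection{Links}
By \cite[Theorem 9.2.1]{BCR}, there is a semialgebraic triangulation of $Z$ in which every stratum is a union of open simplices. We identify $Z$ with this finite simplicial complex and write $\sigma^\circ$ for the interior of a simplex $\sigma$. By Proposition~\ref{prop:LC}, both $\overline{Z_g}$ and
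\[
\partial Z_g:=\overline{Z_g}\setminus Z_g=\bigcup_{h<g}\overline{Z_h}
\]
are subcomplexes. For $\sigma\subset\overline{Z_g}$, let $L_g(\sigma)$ be the link of $\sigma$ in $\overline{Z_g}$. Let $\partial L_g(\sigma)$ be its link in $\partial Z_g$, taken to be empty if $\sigma^\circ\subset Z_g$. For the moment, $\partial$ is only notation.

In any simplicial complex, the open star of $\sigma$ is homeomorphic to the product of $\sigma^\circ$ with the open cone over the link. This is compatible with all subcomplexes containing $\sigma$. Multiplying a small ball in $\sigma^\circ$ by a shortened cone gives a basis of \term{conical neighborhoods} of any point of $\sigma^\circ$.

\begin{proposition}\label{prop:links}
Let $\sigma^\circ\subset Z_f$ and $f\le g$, and put $e=d(g)-\dim\sigma-1$.
\begin{enumerate}
\item If $f=g$, then $L_g(\sigma)$ is homeomorphic to $S^e$.
\item If $f<g$, then $L_g(\sigma)$ is a closed $e$-ball with boundary $\partial L_g(\sigma)$.
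\end{enumerate}
\end{proposition}

\begin{proof}
We induct on $e$. Since $\dim\sigma\le d(f)\le d(g)$, we have $e\geq-1$. If $e=-1$, then $f=g$ and $\sigma$ is maximal in $\overline{Z_g}$, so its link is empty. Assume $e\geq0$, and write $L=L_g(\sigma)$ and $\partial L=\partial L_g(\sigma)$.

\emph{Step 1: $L$ is an $e$-manifold with boundary $\partial L$.} Let $\rho$ be a simplex of $L$. Its link in $L$ is $L_g(\sigma*\rho)$, and $(\sigma*\rho)^\circ$ lies in $Z_g$ exactly when $\rho\not\subset\partial L$. By induction, this link is a sphere of dimension $e-\dim\rho-1$ if $\rho\not\subset\partial L$, and a ball of that dimension otherwise. In the first case, the open star of $\rho$ in $L$ is homeomorphic to $\RR^e$. In the second, it is a half-space with $\rho^\circ$ in its boundary. This proves the claim, except that $L$ might be empty; the next two steps exclude this.

\emph{Step 2: the case $f=g$.} A semialgebraic set is a finite union of smooth semialgebraic submanifolds \cite[Proposition 2.9.10]{BCR}. So there is a point $p\in\sigma^\circ$ near which $\sigma^\circ$ is a smooth submanifold of $Z_g$ of codimension $e+1$. Remove $\sigma$ from small neighborhoods of $p$ in $Z_g$. Conical neighborhoods give a sequence of spaces homotopy equivalent to $L$. Balls in a chart that straightens $\sigma^\circ$ give a sequence of spaces homotopy equivalent to $S^e$. By Lemma~\ref{lem:interleave}, $L\simeq S^e$. Now Step 1 and Theorem~\ref{thm:poincare}(1) prove (1).

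\emph{Step 3: if $f<g$, then $L$ is contractible.} Let $p\in\sigma^\circ$. Each conical neighborhood of $p$ meets $Z_g$ in the product of a ball, an open interval, and $L\setminus\partial L$. The inclusions between these sets are homotopy equivalences. By Proposition~\ref{prop:LC}, the sets are nonempty and one of the inclusions is null-homotopic. So $L\setminus\partial L$ is contractible, and by Step 1 so is $L$.

\emph{Step 4: if $f<g$, then $\partial L$ is a sphere.} Sort the open simplices $\rho^\circ$ of $\partial L$ by the stratum containing $(\sigma*\rho)^\circ$. This partitions $\partial L$ into $L_f(\sigma)$ and the sets $L_h(\sigma)\setminus\partial L_h(\sigma)$ for $f<h<g$. Since $d(h)<d(g)$ for $h<g$, the induction hypothesis describes all of these sets, and Lemma~\ref{lem:coning} applies with $A=L_f(\sigma)$. By Proposition~\ref{prop:intervals},
\[
\partial L\cong L_f(\sigma)*\oc{f,g}\cong S^{d(f)-\dim\sigma-1}*S^{d(g)-d(f)-2}\cong S^{e-1}.
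\]
Steps 1, 3, 4 and Theorem~\ref{thm:poincare}(2) prove (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Fix $g$ and put $d=d(g)$. By Proposition~\ref{prop:links} and the argument of Step 1, $\overline{Z_g}$ is a compact $d$-manifold with boundary $\partial Z_g$. Its interior is $Z_g\cong\RR^d$, so it is contractible.

The interior contains two sequences of neighborhoods of infinity: shrinking open collars with the boundary removed, and complements of growing balls in $\RR^d$. Lemma~\ref{lem:interleave} gives $\partial Z_g\simeq S^{d-1}$. By the two parts of Theorem~\ref{thm:poincare}, $\partial Z_g$ is a sphere and $\overline{Z_g}$ is a closed ball. Its boundary is the union of the cells $Z_f$ with $f<g$, all of smaller dimension. Finally, $Z=\overline{Z_{\hat1}}$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Take $Z=\Gr(k,m)^\Gamma$, $P=\B(k,m)^\Gamma$ and $Z_f=\gcell f$. The greatest element of $\B(k,m)$ lies in $P$. By Proposition~\ref{prop:cells}, $Z$ is a stratified space satisfying (A). By Lemmas~\ref{lem:O} and~\ref{lem:orbit}, each $\Gamma$-orbit $O$ of bridge operators gives a bridge flow $\beta^O$ on $Z$, with $f^+=f^O$.

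If $f\neq\hat1$, then $f$ is not increasing, so some $\xx_i$ enlarges $f$. Then $f$ is low for the flow of the orbit of $\xx_i$. This is (B), and Theorem~\ref{thm:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LG}]
By \cite[Proposition 3.8]{She}, $\LG(n,2n)$ is the fixed locus of the involution $\rot^n\circ\swap$. The index set and the dimensions of its cells are given by \cite[Theorem 1.2]{She}. So (1) follows from Theorem~\ref{thm:sym}, and (2) follows from Lemma~\ref{lem:coning} with $A=\varnothing$.

Write $P=\B^R(n,2n)$. Under the homeomorphism in (2), a point $\sum_ht_hh$ of $\oc P$ belongs to the cell indexed by the largest $h$ with $t_h>0$. The open set $\{t_f>0\}$ contains the cell of $f$. The ratios $t_h/t_f$ identify this set with $\cone\oc{P_{<f}}\times\cone\oc{P_{>f}}$. The first factor is the cell of $f$, and the cell containing a point depends only on its second component. This proves (3).
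\end{proof}

\subsection{Electrical networks and the Ising model}
The space $E_1$ is a point, so let $n\geq2$. For a perfect matching $\tau$ of $[2n]$, let $g_\tau(i)$ be the integer strictly between $i$ and $i+2n$ that is congruent to $\tau(i)$ modulo $2n$. Put $f_\tau(i)=g_\tau(i)-1$, so that $f_\tau\in\B(n-1,2n)$. Let $\operatorname{cr}(\tau)$ be the number of crossings of $\tau$.

\begin{theorem}[{\cite[Sections 4 and 5]{Lam2}, \cite[Proposition 6.2]{GKL1}}]\label{thm:lam}
The space $E_n$ embeds as a linear slice of $\Gr(n-1,2n)$, with the following properties.
\begin{enumerate}
\item Its nonempty intersections with positroid cells are the sets $E_\tau=E_n\cap\cell{f_\tau}$. The order induced on matchings is the uncrossing order.
\item The conductances of a critical cactus network with medial pairing $\tau$ give a bijection $\RR_{>0}^{\operatorname{cr}(\tau)}\to E_\tau$ with polynomial Pl\"ucker coordinates.
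\item For $t>0$, the operators $\exp(t\xx_i)\exp(t\yy_{i-1})$ preserve $E_n$. They add boundary spikes and boundary edges.
\item The top cell, given by $\tau(i)\equiv i+n$, is a smooth submanifold of $\PP(V)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:elec}]
By Theorem~\ref{thm:lam}(1), $Z=E_n$ is a stratified space with $P=\{f_\tau\}$.

\emph{Condition (B).} Let $O=\{\xx_i,\yy_{i-1}\}$. These two operators commute, so $\beta^O_t$ preserves $E_n$ for $t>0$. By Lemma~\ref{lem:bridge}, $\xx_i$ enlarges $f_\tau$ exactly when $g_\tau(i)>g_\tau(i+1)$. Similarly, $\yy_{i-1}$ enlarges $f_\tau$ exactly when $g_\tau^{-1}(i)>g_\tau^{-1}(i+1)$. The two conditions agree, because $g_\tau^{-1}=g_\tau-2n$. So every $f_\tau$ is $O$-pure, and $\beta^O$ is a bridge flow by Lemma~\ref{lem:O}. Every $f\neq\hat1$ is enlarged by some $\xx_i$, so (B) holds.

\emph{Condition (A).} We show that $Z_f$ is a smooth submanifold by downward induction on $f$, starting from Theorem~\ref{thm:lam}(4). Let $f$ be low for $\beta=\beta^O$, and let $p\in Z_f$. By induction, $Y=\beta_{-1}(Z_{f^+})$ is a smooth submanifold. By Lemma~\ref{lem:exit}(2), the map $(q,t)\mapsto\beta_t(q)$ is an open embedding of $Z_f\times(-1,\infty)$ in $Y$.

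Some move in $O$ takes an element of $\M_f$ to a set $J\notin\M_f$. The function $\varphi=\Delta_J/\sum_I\Delta_I$ vanishes on $Z_f$ and has positive derivative along the flow at $p$. So, near $p$, the set $Z_f$ is the zero set of $\varphi|_Y$, and $\varphi|_Y$ has nonzero differential. Hence $Z_f$ is a smooth submanifold, of dimension $\dim Z_{f^+}-1$.

The bijection in Theorem~\ref{thm:lam}(2) is continuous and semialgebraic, so its source and target have the same dimension. By invariance of domain, it is a homeomorphism. This proves (A), and Theorem~\ref{thm:criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ising}]
By definition \cite{GP}, $\OG(n,2n)$ is the fixed locus of $\swap$ in $\Gr(n,2n)$. It is therefore regular by Theorem~\ref{thm:sym}. Its face poset is the uncrossing order on matchings \cite[Section 5]{GP}, which is also the face poset of $E_n$. By Lemma~\ref{lem:coning}, both spaces are homeomorphic to the order complex of this poset, compatibly with the cells.
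\end{proof}

\end{document}
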